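# Thick sets and the optimal control cost for parabolic equations with time-dependent Lipschitz coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Egidi and Veselić proved that the heat equation on $\mathbb R^d$ is null-controllable exactly from thick sets, and they bounded the control cost. We extend the characterization to equations with a time-dependent Lipschitz diffusion matrix and bounded drift and potential. We determine the worst-case small-time cost in this class, up to constants in the exponent. Our bounds also improve the best known ones for the heat equation itself. The main tool is a Remez inequality for time slices of solutions.

## 1. Results

A measurable set $S\subset\mathbb R^d$ is *$(\gamma,a)$-thick* if $|S\cap(x+\prod_j[0,a_j])|\ge\gamma\prod_ja_j$ for all $x$. It is *thick* if this holds for some $\gamma\in(0,1]$ and $a\in(0,\infty)^d$. Put
$$\Gamma=\log(e/\gamma),\qquad \Gamma_*=\begin{cases}1,&d=1,\\ \Gamma,&d\ge2,\end{cases}\qquad Q_R=[-R,R]^d.$$

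For $\Lambda\ge1$ and $\ell>0$, let $\mathcal P(\Lambda,\ell)$ be the class of operators
$$Pu=\partial_tu-\nabla\cdot(A(x,t)\nabla u)+b(x,t)\cdot\nabla u+V(x,t)u$$
with real measurable coefficients and symmetric $A$, such that
$$\Lambda^{-1}\le A\le\Lambda,\qquad \ell|b|\le\Lambda,\qquad \ell^2|V|\le\Lambda,$$
$$\ell\,|A(x,t)-A(x',t')|\le\Lambda\big(|x-x'|+|t-t'|^{1/2}\big).$$
The heat operator lies in $\mathcal P(1,\ell)$ for every $\ell$. Let $C_T\in(0,\infty]$ be the best constant in
$$\|u(T)\|_{L^2(\mathbb R^d)}\le C_T\|u\|_{L^2(S\times(0,T))}\qquad(Pu=0,\ u(0)\in L^2).\tag{1.1}$$
By duality, $C_T$ is the null-control cost in time $T$ of
$$\partial_ty-\nabla\cdot(A\nabla y+by)+Vy=\mathbf 1_Sv,$$
with coefficients evaluated at time $T-t$.

### Previous results

For the heat equation, $C_T<\infty$ if and only if $S$ is thick [EV, WWZZ]. The cost bound of [EV] was improved by Nakić, Täufer, Tautenhahn and Veselić [NTTV]. With $\ell=\max_j a_j$ and $K=K(d)$, their bound is
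$$C_T\le\frac{K\gamma^{-K}}{\sqrt T}\exp\Big(\frac{K\ell^2\Gamma^2}{T}\Big).\tag{1.2}$$

Thickness is also sufficient for time-independent Lipschitz metrics [BM] and bounded potentials [LBM]. These proofs use spectral inequalities, which need an autonomous operator.

For $\partial_t-\Delta+V(x,t)$, Zhu [Z] obtained the cost $e^{C/T}$ from measurable subsets of a bounded interval. Wang and Zhang [WZ] recently proved observability for this operator from thick sets in every dimension. Their theorem gives no explicit cost. Their one-time estimate loses a factor $\exp(CN^{3/2})$, where $N$ measures the logarithmic growth of the solution.

### New results

**Theorem 1.** *Let $P\in\mathcal P(\Lambda,\ell)$ and $T>0$.*

*(i) For measurable $S$, we have $C_T<\infty$ if and only if $S$ is thick.*

*Suppose $S$ is $(\gamma,a)$-thick and $\max_ja_j\le\ell$. There is $K=K(d,\Lambda)$ such that:*

*(ii) $\displaystyle C_T\le\ell^{-1}\exp\Big(K\Gamma+\frac{K\ell^2\Gamma_*^2}{T}\Big)$.*

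*(iii) If $T\ge K\ell^2\Gamma$, then $\displaystyle C_T\le \frac{Ke^{\omega T}}{\sqrt{\gamma T}}$, where $\omega=\|V\|_\infty+\Lambda\|b\|_\infty^2$.*

*Bounds (ii) and (iii) also hold on cubes $(0,L)^d$ with control set $S\cap(0,L)^d$, uniformly in $L\ge\ell$. The boundary conditions may be periodic if $A$ is $L$-periodic, and Dirichlet or Neumann if $A$ is diagonal.*

For the heat equation, (ii) and (iii) together give, for all $T>0$,
$$C_T\le\frac{K}{\sqrt{\gamma T}}\exp\Big(\frac{K\ell^2\Gamma^2}{T}\Big)\quad(d\ge1),\qquad C_T\le\frac{K\gamma^{-K}}{\sqrt T}\exp\Big(\frac{K\ell^2}{T}\Big)\quad(d=1).$$
Both improve (1.2). The first has the optimal prefactor. In the second, the density $\gamma$ has disappeared from the exponential rate.

**Theorem 2.** *There are $c=c(d)>0$ and $\Lambda_0$ with the following properties. Let $a=(\ell,\dots,\ell)$ and $0<\gamma\le1/2$.*

*(a) For the heat equation and some $(\gamma,a)$-thick set, for all $T>0$,*
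$$\gamma T\,C_T^2\ge\max\big\{1,\ c\gamma^{-2}e^{-8\pi^2T/\ell^2},\ c\,e^{\ell^2/(64T)}\big\}.$$

*Now let $d\ge2$, $\gamma\le c$ and $T\le c\ell^2$.*

*(b) For some $P\in\mathcal P(\Lambda_0,\ell)$ and some $(\gamma,a)$-thick set, $\sqrt T\,C_T\ge\exp(c\ell^2\Gamma^2/T)$.*

*(c) For the heat equation and some $(\gamma,a)$-thick set, $\sqrt T\,C_T\ge\exp(c\ell^2\Gamma^{2-2/d}/T)$.*

Hence, in every dimension, for $\Lambda\ge\Lambda_0$, $\gamma\le1/2$ and $T\le c\ell^2$,
$$\sup_{P\in\mathcal P(\Lambda,\ell),\ S\ (\gamma,a)\text{-thick}}\ \log\big(\sqrt T\,C_T\big)\asymp\Gamma+\frac{\ell^2\Gamma_*^2}{T}.$$
When $d=1$, the same formula holds for the heat equation alone and for all $T$. Part (a) also shows that the factor $(\gamma T)^{-1/2}$ and the time threshold $\ell^2\Gamma$ in Theorem 1(iii) are optimal.

We do not track the dependence of $K$ on $d$. For the heat equation alone in $d\ge2$, we show only that the optimal power of $\Gamma$ lies in $[2-2/d,2]$.

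The upper bounds rest on the following local result, whose loss is $e^{CN}$.

**Theorem 3 (Remez inequality).** *Let $P\in\mathcal P(\Lambda,1)$ and $R,N\ge1$. Suppose $Pu=0$ in $\Omega=(-R-1,R+1)^d\times(-1/N,0]$ and*
$$0<M:=\sup_\Omega|u|\le e^N\max_{Q_R}|u(\cdot,0)|.$$
*Then, with $c,C$ depending only on $d,\Lambda,R$,*
$$|\{x\in Q_R:|u(x,0)|\le\varepsilon M\}|\le C\varepsilon^{c/N}\qquad(\varepsilon>0).$$
*Consequently $M\le e^{CN\Gamma}\|u(\cdot,0)\|_{L^2(E)}$ whenever $E\subset Q_R$ and $|E|\ge\gamma$.*

### Methods and standard facts

The Gaussian frequency function is due to Poon [P]. Its localized, time-shifted form comes from [EFV]; see [HJ] for variable coefficients. We need it on cylinders of height $1/N$, with bounds linear in $N$. The subdivision argument of Section 3 adapts the elliptic argument of Logunov and Malinnikova [LM]. The telescoping argument is Miller's [M]. Theorem 2(b) is inspired by the spherical examples of Laurent and Léautaud [LL].

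Solutions may be assumed real. Let $[u]_r$ denote the root mean square of $u$ over $B_r(x)\times(t-r^2,t]$. We use four standard facts about $P\in\mathcal P(\Lambda,1)$; see [L, A]. In the first two, $Pu=0$ in the cylinder appearing on the right.

* **(F1) Interior estimates.** The functions $u,\nabla u$ are continuous, and $\partial_tu,\nabla^2u\in L^2_{\rm loc}$ up to the top time. For $r\le1$,
$$|u(x,t)|+r|\nabla u(x,t)|+r^2[\nabla^2u]_{r/2}\le C[u]_r.$$
* **(F2) De Giorgi–Nash.** If $|b|\le R^{-1}$, $|V|\le R^{-2}$ and $r\le R/2$, then $\operatorname{osc}_{B_r(x)}u(\cdot,t)\le C(r/R)^\alpha[u]_R$. Here $C,\alpha>0$ depend only on $d,\Lambda$.
* **(F3) Aronson's bounds.** On bounded time intervals, the fundamental solution is bounded above and below by kernels of the form $C(t-s)^{-d/2}e^{-c|x-y|^2/(t-s)}$.
* **(F4) Energy.** For $L^2$ solutions, $e^{-\omega t}\|u(t)\|_{L^2}$ is nonincreasing.

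## 2. A frequency estimate

Write $m(y,r)=\max_{|x-y|\le r}|u(x,0)|$. In this section, constants depend only on $d$ unless indicated.

**Lemma 4.** *There are $\delta,\sigma\in(0,1/100)$ and $N_0,C\ge1$ with the following property. Let $N\ge N_0$. Suppose that $Pu=0$ in $B_1\times(-1/N,0]$, and that there*
$$|u|,|b|,|V|\le1,\qquad |A(x,t)-A(x',t')|\le\delta(|x-x'|+|t-t'|^{1/2}).$$
*Suppose also that $A(0,0)=I$ and $m(0,\sigma)\ge e^{-N}$. Then, for $0<r\le\sigma$ and $\nu=22N$,*
$$|u(x,t)|\le e^{C\nu(1+|x|^2/r^2)}\,m(0,r)\qquad\Big(|x|\le\tfrac14,\ -\frac{r^2}{64\nu}\le t\le0\Big).\tag{2.1}$$
*Given $\eta\in(0,1)$, (2.1) also holds with $\nu=\eta N$, provided that $|u(0,0)|\ge e^{-N}$ and that $r$ and $1/N$ are small enough in terms of $\eta$ and $d$.*

**Proof.** We choose $\delta$, then $\sigma$, then $N_0$. Put $\theta=\sigma^2/N$ and $A_0=A(\cdot,0)$. Fix $\chi\in C_c^\infty(B_{3/4})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. For $0<\varepsilon\le\theta$ and $\varepsilon\le s\le5\theta$, define
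$$w(x,s)=\chi(x)u(x,\varepsilon-s),\qquad\phi=\frac{|x|^2}{8s},\qquad f=e^{-\phi}w,$$
$$H=-\nabla\cdot A_0\nabla+W,\qquad W=\frac{2|x|^2-A_0x\cdot x}{16s^2}\ge\frac{|x|^2}{32s^2}.$$
With norms and inner products in $L^2(B_1)$, put
$$h(s)=\|f\|^2,\qquad D(s)=\langle Hf,f\rangle,\qquad n(s)=sD/h.$$
By (F1), $h$ and $D$ are absolutely continuous. We have $D\asymp\|\nabla f\|^2+s^{-2}\||x|f\|^2$, so Heisenberg's inequality gives $h\le CsD$. Also $h\le(4\pi s)^{d/2}\le1$. For small $\delta$,
$$\sum_{j+k\le2}s^{(j-k-2)/2}\,\||x|^k\nabla^jf\|\le C\|Hf\|.\tag{2.2}$$
Indeed, for $H_0=-\Delta+|x|^2/(16s^2)$ this is the standard harmonic oscillator estimate, rescaled. Moreover, $\|(H-H_0)f\|$ is at most $C\delta$ times the left side.

*Step 1: differential inequalities.* Call $s$ *regular* if $h(s)\ge e^{-1/(20s)}$. We claim that, for small $\sigma$ and almost every regular $s$,
$$n\le\frac{sh'}h\le3n,\qquad(\log n)'\ge-C\big(1+n+\sqrt{n/s}\big).\tag{2.3}$$

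Let $X=A_0x/(2s)$ and $Yf=\partial_sf+X\cdot\nabla f+\frac12(\nabla\cdot X)f$. Direct computation gives
$$Yf=Hf+g,\qquad g=e^{-\phi}\big(\partial_sw+\nabla\cdot A_0\nabla w\big).$$
By (F1), $|\nabla u|\le C\sqrt N$ on $B_{3/4}\times[-5\theta,0]$. With $\tilde A=A(\cdot,\varepsilon-s)$, the equation for $u$ therefore gives
$$e^\phi g=\nabla\cdot\big((A_0-\tilde A)\nabla w\big)+F,\qquad|F|\le|w|+|\nabla w|+C\sqrt N\,\mathbf 1_{\{|x|\ge1/2\}}.$$
Since $N\le1/s$, at regular $s$ we have $Ne^{-1/(16s)}\le Ch$. Thus $\|e^{-\phi}F\|\le CD^{1/2}$. The matrix $A_0-\tilde A$ is Lipschitz and bounded by $\sqrt s$. Hence
$$\|g\|\le C\sqrt s\,\|Hf\|+CD^{1/2},\qquad|\langle g,f\rangle|\le C\sqrt s\,D.\tag{2.4}$$
The first bound uses (2.2), and the second uses one integration by parts. Since $h'=2\langle Yf,f\rangle=2D+2\langle g,f\rangle$, the first part of (2.3) follows.

Write $D=D_1+D_2$, where $D_1=\int A_0\nabla f\cdot\nabla f$ and $D_2=\int Wf^2$. Integration by parts gives the Rellich identity
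$$2\langle Hf,X\cdot\nabla f\rangle=\int\Big(2A_0^{ij}\,\partial_jX^k\,\partial_if\,\partial_kf-\nabla\cdot(XA_0^{ij})\,\partial_if\,\partial_jf-\nabla\cdot(XW)f^2\Big).$$
Here $\partial_jX^k=(\delta_{jk}+O(|x|))/(2s)$ and $X\cdot\nabla W=(1+O(|x|))W/s$. Consequently
$$\begin{aligned}
2s\langle Hf,\partial_sf\rangle&=sD'+2D_2,\\
2s\langle Hf,X\cdot\nabla f\rangle&=D_1-D_2-\tfrac d2D+O\Big(\int|x|\,(|\nabla f|^2+Wf^2)\Big),\\
s\langle Hf,(\nabla\cdot X)f\rangle&=\tfrac d2D+O\big(\|Hf\|\,\||x|f\|\big).
\end{aligned}$$
By Cauchy–Schwarz and (2.2), both errors are $O(s\|Hf\|D^{1/2})$. Adding the three lines,
$$(sD)'=2s\langle Hf,Yf\rangle+O(s\|Hf\|D^{1/2}).$$

Let $\mu=D/h=n/s$ and $\Sigma=\|Hf-\mu f\|$. Since $Hf-\mu f\perp f$,
$$\begin{aligned}hn'&=2s\langle Hf-\mu f,Hf+g\rangle+O(s\|Hf\|D^{1/2})\\&\ge s\Sigma^2-s\|g\|^2-Cs\|Hf\|D^{1/2}.\end{aligned}$$
Insert (2.4) and $\|Hf\|\le\Sigma+\mu h^{1/2}$, and use Young's inequality:
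$$hn'\ge(\tfrac12-Cs)\,s\Sigma^2-Ch\,(s^2\mu^2+s\mu+s\mu^{3/2}).$$
This proves (2.3).

*Step 2: a starting time.* Write $h_\varepsilon$ to show the dependence on $\varepsilon$. Apply (F1) with radius $\sqrt\theta$ at a point of $\overline B_\sigma$ where $|u(\cdot,0)|\ge e^{-N}$. For $s\ge\theta$ we have $e^{-2\phi}\ge e^{-N}$ on $B_{2\sigma}$. So some $s\in[\theta,2\theta]$ satisfies
$$h_\theta(s)\ge c\,\theta^{d/2}e^{-3N}.$$
For large $N_0$ this exceeds $e^{-100N}$, and $e^{-100N}>e^{-1/(20s)}$ for all $s\le5\theta$. Since $h_\theta$ increases on intervals of regular times, the lower bound persists on $[2\theta,5\theta]$.

For $s\in[2\theta,4\theta]$, Cauchy–Schwarz gives
$$h_\theta(s+\theta-\varepsilon)\le\int\chi^2u(x,\varepsilon-s)^2e^{-|x|^2/(8s)}dx\le Ch_\varepsilon(s)^{1/2}.$$
For large $N_0$ we conclude that $e^{-7N}\le h_\varepsilon\le1$ on $[2\theta,4\theta]$. By (2.3), some $s_*\in[2\theta,4\theta]$ has $n(s_*)\le7N/\log2<11N$.

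*Step 3: almost monotonicity.* Let $[s_1,s_*]\subset[\varepsilon,s_*]$ be the maximal interval of regular times on which $n\le22N$. We have
$$\int_0^{4\theta}\big(1+N+\sqrt{N/s}\big)\,ds\le C\sigma.$$
For small $\sigma$, (2.3) therefore gives $n(s)\le2n(s')$ whenever $s_1\le s\le s'\le s_*$. In particular $n(s_1)<22N$. On the same interval,
$$\Big(\log h+\frac1{20s}\Big)'\le\frac{66N}s-\frac1{20s^2}<0,$$
so $h(s_1)>e^{-1/(20s_1)}$. Both inequalities at $s_1$ are strict, which forces $s_1=\varepsilon$. Thus (2.3) holds on $[\varepsilon,2\theta]$, and
$$n(s)\le22N,\qquad n(s)\le2n(s')\qquad(\varepsilon\le s\le s'\le2\theta).\tag{2.5}$$

*Step 4: from frequency to growth.* Take $\nu\ge1$ and $\varepsilon=r^2/(64\nu)$, and suppose $\varepsilon\le\theta/3$. For $|x|\le1/4$ and $-\varepsilon\le t\le0$, (F1) with radius $\sqrt\varepsilon$ and the monotonicity of $h$ give
$$u(x,t)^2\le C\varepsilon^{-d/2}e^{|x|^2/(2\varepsilon)}h(3\varepsilon).\tag{2.6}$$
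Suppose that $n\le\nu$ on $[\varepsilon,3\varepsilon]$. Then $h(3\varepsilon)\le3^{3\nu}h(\varepsilon)$, and
$$\int|x|^2f(x,\varepsilon)^2dx\le32\varepsilon^2D(\varepsilon)\le\tfrac12r^2h(\varepsilon).$$
So at least half of $h(\varepsilon)$ comes from $B_r$, and $h(\varepsilon)\le C\varepsilon^{d/2}m(0,r)^2$. Now (2.6) implies (2.1). By (2.5), this argument applies with $\nu=22N$.

*Step 5: the frequency drops at a point where $u$ is large.* Let $\nu=\eta N$ and $|u(0,0)|\ge e^{-N}$. The ratio $\theta/\varepsilon=64\eta\sigma^2/r^2$ is large when $r$ is small. By (2.6), $h(3\varepsilon)\ge c\,\varepsilon^{d/2}e^{-2N}$. For $s\in[\varepsilon,3\varepsilon]$, (2.3) and (2.5) give
$$\frac{n(s)}2\log\frac{2\theta}{3\varepsilon}\le\log\frac{h(2\theta)}{h(3\varepsilon)}\le2N+C+\frac d2\log\frac\theta\varepsilon.$$
Thus $n(s)\le C+CN/\log(\theta/\varepsilon)\le\eta N$ when $r$ and $1/N$ are small. Step 4 completes the proof. ∎

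## 3. Proof of Theorem 3

From now on, constants may depend on $\Lambda$. Put $\lambda=\delta\Lambda^{-3}$ and $\rho=\sigma\lambda/(3\sqrt\Lambda)$. For $0<r\le\rho$, say that $(y,r)$ has *order $\le N$* if $Pu=0$ in
$$Z(y,r,N)=B_{r/\rho}(y)\times\big(-r^2/(\rho^2N),0\big]$$
and $0<\sup_{Z(y,r,N)}|u|\le e^Nm(y,r)$. This property persists when $N$ increases. It implies
$$m(y,2r)\le e^Nm(y,r).\tag{3.1}$$

**Lemma 5.** *Suppose $(y,r)$ has order $\le N$, with $N\ge N_0$.*

*(a) If $|z-y|\le2r$ and $0<r'\le\rho r$, then $(z,r')$ has order $\le C_1N$, where $C_1=C_1(d,\Lambda)\ge1$.*

*(b) For each $\eta\in(0,1)$ there are $\kappa_\eta\in(0,\rho]$ and $N_\eta$, depending only on $\eta,d,\Lambda$, with this property. If $N\ge N_\eta$ and $z$ maximizes $|u(\cdot,0)|$ on $\overline B_r(y)$, then $(z,\kappa_\eta r)$ has order $\le\eta N$.*

**Proof.** Consider the change of variables
$$(x,t)\mapsto\Big(z+\frac{\lambda r}\rho A(z,0)^{1/2}x,\ \frac{\lambda^2r^2}{\rho^2}t\Big).$$
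It maps $B_1\times(-1/N,0]$ into $Z=Z(y,r,N)$, and the image of $\overline B_\sigma$ contains $\overline B_r(y)$. So the pullback of $u/\sup_Z|u|$ satisfies the hypotheses of Lemma 4.

Put $\tilde r=\sigma r'/(3\Lambda r)$. The image of $B_{\tilde r}$ lies in $B_{r'}(z)$. The preimage of $Z(z,r',N')$ lies in the region
$$|x|\le\Lambda\tilde r/\rho\le\tfrac14,\qquad-\Lambda\tilde r^2/(\rho^2N')\le t\le0.$$
Therefore (2.1), with radius $\tilde r$, shows that $m(z,r')>0$ and that $(z,r')$ has order $\le C\nu$. The choice $\nu=22N$ proves (a).

In (b), the pullback has modulus at least $e^{-N}$ at the origin. We may therefore take $\nu=\eta N/C$. ∎

Say that a closed cube $q$ of diameter at most $\rho$ has *class $N$* if $(z,r)$ has order $\le N$ for all $z\in q$ and $0<r\le\operatorname{diam}q$. Subcubes inherit the class. Write $m(q)=\max_q|u(\cdot,0)|$.

**Lemma 6.** *If $q$ has class $N\ge1$, then*
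$$\frac1{|q|}\int_q\Big(\frac{m(q)}{|u(x,0)|}\Big)^{c/N}dx\le4.$$

**Proof.** Let $\eta=1/(2C_1)$ and $N_1=\max(N_\eta,N_0/\eta)$. Divide a cube $q$ of class $N$ into $J^d$ congruent children. For a large $J=J(d,\Lambda)$ and some $C_2\ge1$, we claim:

1. Every child $q'$ satisfies $m(q)\le e^{C_2N}m(q')$.
2. If $N\ge N_1$, some child has class $N/2$.
3. If $N=N_1$, some child $q'$ satisfies $m(q')\le2\min_{q'}|u(\cdot,0)|$.

Claim 1 follows by iterating (3.1) at the centre of $q'$.

For the other two, let $\overline B_r(y)$ be the ball inscribed in $q$. Let $z$ maximize $|u(\cdot,0)|$ on this ball, and let $q'$ be a child containing $z$. By Lemma 5(b), $(z,\kappa_\eta r)$ has order $\le\eta N$. By Lemma 5(a), $q'$ has class $C_1\eta N=N/2$ once $\operatorname{diam}q'\le\rho\kappa_\eta r$. This proves claim 2.

If $N=N_1$, then (F1) gives $|\nabla u(\cdot,0)|\le C\sqrt{N_1}\,e^{N_1}|u(z,0)|/r$ on $B_{2r}(y)$. This proves claim 3 for large $J$.

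Let $k_0\ge0$ be minimal with $2^{k_0}N_1\ge N$. Put
$$\beta=J^{-d},\qquad p=\frac\beta{4C_22^{k_0}N_1}\ge\frac cN,\qquad x_k=pC_22^kN_1.$$
Fix $\Xi>1$. Let $I_k\le\Xi$ be the supremum, over cubes $q$ of class $2^kN_1$, of the mean over $q$ of
$$\min\{\Xi,(m(q)/|u(\cdot,0)|)^p\}.$$
Set $I_{-1}=2$. The three claims give, for $0\le k\le k_0$,
$$I_k\le e^{x_k}\big((1-\beta)I_k+\beta I_{k-1}\big).$$
Since $e^{-x}\ge1-x$, this implies $(1-x_k/\beta)I_k\le I_{k-1}$. As $\sum_{k\le k_0}x_k/\beta\le1/2$, we obtain $I_{k_0}\le4$. Let $\Xi\to\infty$. ∎

**Proof of Theorem 3.** Tile $Q_R$ by congruent cubes with diameter in $[\rho^2/4,\rho^2/2]$. Suppose a tile $q$ satisfies $m(q)\ge e^{-N'}M$, where $N'\ge\max(N,N_0)$, and let $y\in q$ attain $m(q)$. Then $(y,\rho)$ has order $\le N'$.

By Lemma 5(a), every tile $q'$ meeting $q$ has class $C_1N'$. The same lemma lets us iterate (3.1) at the centre of $q'$ up to radius $\rho^2$. This gives $m(q')\ge e^{-CN'}M$.

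By hypothesis, some tile satisfies the initial assumption with $N'=\max(N,N_0)$. After a bounded number of steps, every tile $q$ has class $CN$ and $m(q)\ge e^{-CN}M$. Lemma 6 then gives
$$\int_{Q_R}\big(M/|u(x,0)|\big)^{c/N}dx\le C.$$
Chebyshev's inequality proves the first assertion. For the second, choose $\varepsilon$ with $C\varepsilon^{c/N}=\gamma/2$. Then $\|u(\cdot,0)\|_{L^2(E)}\ge\varepsilon M\sqrt{\gamma/2}$. ∎

## 4. Proof of Theorem 1

Parabolic scaling preserves $\sqrt T\,C_T$, so assume $\ell=1$. The cube $Q_1$ contains non-overlapping translates of $\prod_j[0,a_j]$ of total volume at least $1$. Hence
$$|S\cap(x+Q_1)|\ge\gamma\qquad\text{for all }x.\tag{4.1}$$
Write $\|\cdot\|$ and $\|\cdot\|_S$ for the norms of $L^2(\mathbb R^d)$ and $L^2(S)$.

### One time step

Let $N\ge4$ and $t\ge3/N$. Let $M(x)$ be the supremum of $|u|$ over $(x+Q_5)\times(t-2/N,t]$. By (F1) with radius $N^{-1/2}$, Fubini's theorem and (F4),
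$$\|M\|\le CN^{d/4}\|u(t-3/N)\|.$$
If $|u(x,t)|>e^{-N}M(x)$, then Theorem 3 and (4.1) give
$$|u(x,t)|\le e^{CN\Gamma}\|u(t)\|_{L^2(S\cap(x+Q_1))}.\tag{4.2}$$
At all other points, $|u(x,t)|\le e^{-N}M(x)$. Taking $L^2$ norms in $x$,
$$\|u(t)\|\le e^{CN\Gamma}\|u(t)\|_S+CN^{d/4}e^{-N}\|u(t-3/N)\|.\tag{4.3}$$

In one dimension, observing over a time interval improves (4.2).

**Lemma 7.** *If $d=1$ and $|u(x,t)|>e^{-N}M(x)$, then*
$$|u(x,t)|\le\gamma^{-10}e^{CN}\|u\|_{L^2((S\cap[x+1,x+3])\times(t-1/N,t))}.$$

**Proof.** Normalize so that $(x,t)=(0,0)$ and $M(x)=1$. Let $\mathcal O$ be the norm on the right, and let $\mathcal T=(-1/N,0]$. By (F1), $\|u_{xx}\|^2_{L^2([1,3]\times\mathcal T)}\le CN$.

Divide $[1,3]$ into equal intervals of length $l$. By (4.1), at least $\gamma/(2l)$ of them satisfy $|S\cap I|\ge\gamma l/4$. Choose such an interval $I$ with
$$\|u_{xx}\|_{L^2(I\times\mathcal T)}^2\le CNl/\gamma.$$
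Every $\psi\in H^2(I)$ satisfies
$$\|\psi\|_{L^2(I)}+l\|\psi'\|_{L^2(I)}\le C\gamma^{-3/2}\big(\|\psi\|_{L^2(S\cap I)}+l^2\|\psi''\|_{L^2(I)}\big).$$
Indeed, an affine $\psi$ satisfies $|\psi|\ge c\gamma\max_I|\psi|$ on half of $S\cap I$. The general case follows by subtracting an affine approximation.

Let $\chi$ equal $1$ to the left of $I$ and $0$ to its right, with $0\le\chi\le1$ and $l|\chi'|+l^2|\chi''|\le C$. Then $g=P(\chi u)$ satisfies $|g|\le C(l^{-2}|u|+l^{-1}|u_x|)\mathbf 1_I$. Solve $Pw=g$ on $\mathbb R\times\mathcal T$ with zero initial data. By (F3), the fundamental solution has spatial $L^2$ norm at most $C(t-s)^{-1/4}$. Hence
$$\|w\|_\infty\le C\|g\|_{L^2}\le C\gamma^{-3/2}\big(l^{-2}\mathcal O+\sqrt{Nl/\gamma}\big).$$

We claim that $\|w\|_\infty\ge e^{-CN}$. We may assume $\|w\|_\infty\le e^{-N}/2$. Then $v=\chi u-w$ solves $Pv=0$, with $|v|\le2$ on $Q_5\times\mathcal T$ and $|v(0,0)|\ge e^{-N}/2$. On $[3,4]$ we have $v=-w$. Theorem 3, with $R=4$, $E=[3,4]$ and $N+2$ in place of $N$, proves the claim.

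Therefore $e^{-C_3N}\le\gamma^{-3/2}l^{-2}\mathcal O+\gamma^{-2}\sqrt l$ for some constant $C_3$. Choose $l\asymp\gamma^4e^{-2C_3N}$ so that the last term is at most $e^{-C_3N}/2$. This gives $\mathcal O\ge\gamma^{10}e^{-CN}$. ∎

### Proof of (ii)

There are $\tau_*>0$ and $\Theta=C\Gamma_*\ge1$ such that, for $0<\tau\le\min(\tau_*,t)$,
$$\|u(t)\|^2\le e^{C\Gamma+\Theta/\tau}\int_{t-\tau}^t\|u(s)\|_S^2\,ds+e^{-1/\tau}\|u(t-\tau)\|^2.\tag{4.4}$$
For $d\ge2$, apply (4.3) with $N=6/\tau$ at each time in $(t-\tau/2,t)$, then square, use (F4) and average. For $d=1$, repeat the derivation of (4.3) with $N=3/\tau$, using Lemma 7 in place of (4.2).

Put
$$\tau_0=\min\Big(\tau_*,\frac T{\Theta+1}\Big),\qquad\tau_{j+1}=\frac{\Theta\,\tau_j}{\Theta+1},\qquad t_0=T,\qquad t_{j+1}=t_j-\tau_j.$$
Then $\sum_j\tau_j\le T$, and (4.4) becomes
$$e^{-\Theta/\tau_j}\|u(t_j)\|^2-e^{-\Theta/\tau_{j+1}}\|u(t_{j+1})\|^2\le e^{C\Gamma}\int_{t_{j+1}}^{t_j}\|u(s)\|_S^2\,ds.$$
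Summing over $j$ gives
$$C_T^2\le e^{C\Gamma+\Theta/\tau_0}\le\exp\big(C'\Gamma+C'\Gamma_*^2/T\big).$$

### Proof of (iii)

Let $R\ge2\sqrt d$ be a constant fixed below. If $\omega>R^{-2}$, then (iii) follows from (ii), because $\sqrt T e^{C\Gamma}\le Ke^{T/R^2}$ for $T\ge K\Gamma$.

Suppose $\omega\le R^{-2}$. For $t\ge R^2$, (4.1) and (F2) give
$$|u(x,t)|\le\gamma^{-1/2}\|u(t)\|_{L^2(S\cap(x+Q_1))}+CR^{-\alpha}[u]_R.$$
Square, integrate in $x$, and use (F4) with $e^{\omega R^2}\le e$. For a large $R=R(d,\Lambda)$ we get
$$\|u(t)\|^2\le C\gamma^{-1}\|u(t)\|_S^2+\tfrac14\|u(t-R^2)\|^2.$$
For $t\in[T/2,T]$, iterate this $k=\lfloor T/(4R^2)\rfloor$ times. The remaining term is evaluated at a time at least $T/4\ge\Gamma$, so (ii) bounds it. Integrating in $t$,
$$\int_{T/2}^T\|u(t)\|^2dt\le\big(C\gamma^{-1}+T4^{-k}e^{C\Gamma}\big)\int_0^T\|u(t)\|_S^2\,dt.$$
For $T\ge K\Gamma$ with $K$ large, $T4^{-k}e^{C\Gamma}\le1$. By (F4), the left side is at least $\frac T2e^{-\omega T}\|u(T)\|^2$. This proves (iii).

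### Proof of (i)

For any $\ell'>0$, the operator $P$ lies in $\mathcal P(\Lambda',\ell')$ for some $\Lambda'$. So (ii) shows that thickness is sufficient.

For necessity we argue as in [EV]. If $S$ is not thick, there are points $x_k$ with $|S\cap B_k(x_k)|\to0$. Let $Pu_k=0$ with $u_k(0)=\mathbf 1_{B_1(x_k)}$. By (F3), $\|u_k(T)\|\ge c$ and $0\le u_k\le Ce^{-c|x-x_k|^2}$ for $t\in[0,T]$, with constants independent of $k$. Hence $\|u_k\|_{L^2(S\times(0,T))}\to0$, and $C_T=\infty$.

### Cubes

In the periodic case, extend all data periodically. In the Dirichlet and Neumann cases, reflect across the faces. Reflect $u$ oddly or evenly, respectively. Reflect $A$, $V$ and the control set evenly, and $b$ as a vector field. Since $A$ is diagonal, this gives a $2L$-periodic solution for an operator of the same class.

Each cube $x+Q_1$ contains a unit cube lying in a single copy of $[0,L]^d$. So the extended set satisfies (4.1) with $2^{-d}\gamma$ in place of $\gamma$. The proofs of (ii) and (iii) now apply unchanged, with all global integrals taken over a period cell. ∎

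**Remark (moving sets).** Let $\ell=1$. Suppose the slices $S_t$ of a measurable space-time set satisfy (4.1) for $t$ in a set $\mathcal A\subset(0,T)$ of positive measure. Then
$$\|u(T)\|\le\exp\big(\omega T+K\Gamma+K\Gamma^2/|\mathcal A|\big)\int_{\mathcal A}\|u(t)\|_{L^2(S_t)}\,dt,$$
which extends and quantifies [WZ, Theorem 1.2].

To see this, define $\tau_j$ as above with $\Theta=C\Gamma$ and with $|\mathcal A|$ in place of $T$. Following [WZ], choose $t_0=T>t_1>\cdots$ with $|\mathcal A\cap(t_{j+1},t_j)|=\tau_j$. Put $\mathcal E_j=e^{-\omega t_j}\|u(t_j)\|$. Average (4.3), with $N=6/\tau_j$, over $\mathcal A\cap(t_{j+1}+\tau_j/2,t_j)$. This gives
$$\mathcal E_j\le e^{\Theta/\tau_j}\int_{\mathcal A\cap(t_{j+1},t_j)}\|u(t)\|_{L^2(S_t)}\,dt+e^{-1/\tau_j}\mathcal E_{j+1},$$
which telescopes as before.

## 5. Proof of Theorem 2

Suppose $P$ and $S$ are periodic in $x$. Then (1.1) holds, with the same constant, for bounded periodic solutions with norms taken over one cell. Indeed, by (F3), the solution with initial value $u(0)\mathbf 1_{Q_k}$ differs from $u\mathbf 1_{Q_k}$ by at most $Ce^{-c\operatorname{dist}(x,\partial Q_k)^2}$. Apply (1.1) to it, divide by $k^{d/2}$, and let $k\to\infty$.

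By scaling, we may choose $\ell$ separately in each part.

### Part (a)

Let $\ell=1$ and $S=\{\operatorname{dist}(x_1,\mathbb Z)\le\gamma/2\}$. The solution $u=1$ gives the first bound. The solution $e^{-4\pi^2t}\sin2\pi x_1$ has modulus at most $\pi\gamma$ on $S$, and gives the second.

For the third, take the periodic heat kernel in $x_1$ with pole at $x_1=1/2$, $t=-\varepsilon$. Its mean is $1$, so its $L^2$ norm is at least $1$. The poles are at distance at least $1/4$ from $S$. Hence the kernel is at most $Ce^{-1/(128(T+\varepsilon))}$ on $S\times(0,T)$. Let $\varepsilon\to0$.

### Part (b)

It suffices to treat $d=2$, since we can add variables on which nothing depends. Let $\ell=2$ and $T\le1$. Work on $\mathbb R^2/(2\mathbb Z)^2$, with polar coordinates $(r,\vartheta)$ near $0$.

Fix a smooth, periodic, positive definite matrix $A(x)$ such that
$$A=(1-r^2)^{-1}\big(I-(2-r^2)\,x\otimes x\big)\qquad(r\le0.95).$$
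In this disc,
$$\mathcal L:=\nabla\cdot A\nabla=\frac1r\partial_r\big(r(1-r^2)\partial_r\big)+\frac{\partial_\vartheta^2}{r^2(1-r^2)},$$
which is the Laplacian of a round sphere in area-preserving coordinates. Put $G=2r\sqrt{1-r^2}$ and $\mu=4k(k+1)$, for a large integer $k$. Direct computation gives $(\mathcal L+\mu)(G^k\cos k\vartheta)=0$.

Let $w=\zeta G^k\cos k\vartheta$, where the cutoff $\zeta$ equals $1$ for $r\le0.9$ and is supported in $r\le0.95$. Since $G<0.79$ for $0.9\le r\le0.95$,
$$\|(\mathcal L+\mu)w\|_{H^3}\le C\,0.8^k.$$
Let $\Pi$ be the spectral projection of $\mathcal L+\mu$ onto $[-1,1]$, and put $z=e^{t(\mathcal L+\mu)}\Pi w-w$. For $0\le t\le1$ we have $|e^{t\xi}\mathbf 1_{\{|\xi|\le1\}}-1|\le2|\xi|$. The spectral theorem and Sobolev embedding therefore give
$$\|z(t)\|_{C^1}\le C\,0.8^k.$$

Take a smooth $\chi$ that vanishes for $r\le0.6$ and equals $1$ outside $\{r<0.8\}$. Set $u=e^{-\mu t}(w+\chi z)$. Then
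$$(\partial_t-\mathcal L)u=-e^{-\mu t}[\mathcal L,\chi]z.$$
The right side is $O(e^{-\mu t}0.8^k)$ and is supported in the annulus $0.6\le r\le0.8$. On that annulus $G\ge0.96$, so $w^2+|\nabla w|^2\ge0.96^{2k}$. Define
$$(V,b)=-\frac{(\partial_t-\mathcal L)u}{u^2+|\nabla u|^2}\,(u,\nabla u)$$
on the annulus for $0\le t\le1$, and $(V,b)=0$ elsewhere. For large $k$ we have $|V|,|b|\le1$. Thus $Pu=0$ with $P\in\mathcal P(\Lambda_0,2)$, where $\Lambda_0$ is independent of $k$.

Let $S$ be the periodized disc $r\le2\sqrt{\gamma/\pi}$, which is $(\gamma,a)$-thick. For small $\gamma$ we have $|u|\le(2r)^k\le e^{-k\Gamma/4}$ on $S$. Integration over $0.5\le r\le0.6$ gives $\|u(T)\|\ge c\,0.8^ke^{-\mu T}$. Hence, for large $k$,
$$\sqrt T\,C_T\ge\exp\big(k\Gamma/4-k-8k^2T\big).$$
Choose $k=\lfloor\Gamma/(128T)\rfloor$, which is large when $\gamma$ is small. The exponent is then at least $k\Gamma/8\ge c\Gamma^2/T$.

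### Part (c)

Let $\ell=2\pi$, $T\le1/(64d^2)$, and $S=Q_r+(2\pi\mathbb Z)^d$ with $r=\pi\gamma^{1/d}$. Put
$$k=\Big\lfloor\frac{\Gamma^{1-2/d}}{64d^2T}\Big\rfloor\ge1,\qquad J=\lceil k\Gamma\rceil,\qquad n=2\lceil k\Gamma^{1/d}\rceil.$$
Let $\mathcal V$ be the span of the polynomials $\xi^\alpha|\xi|^{2j}$ with $|\alpha|<k$ and $j<J$. Write $\xi=(\xi_1,\xi')$ and substitute $\xi_1^2=|\xi|^2-|\xi'|^2$. This shows that $\mathcal V$ lies in the span of the polynomials $\xi_1^i\xi'^\beta|\xi|^{2j}$ with $i\le1$, $|\beta|<k$ and $j<2J$. Hence
$$\dim\mathcal V\le4k^{d-1}J<(2n+1)^d.$$
So there are coefficients $c_\xi$, indexed by $\xi\in\mathbb Z^d\cap Q_n$, with $\sum|c_\xi|=1$ and $\sum c_\xi\,p(\xi)=0$ for all $p\in\mathcal V$. Let
$$u=\sum_\xi c_\xi e^{ix\cdot\xi-t|\xi|^2}.$$

On $Q_r\times[0,T]$ we have $|x\cdot\xi|\le dnr$ and $t|\xi|^2\le k\Gamma/(4d)$. Replace $e^{ix\cdot\xi}$ and $e^{-t|\xi|^2}$ by the first $k$ and $J$ terms of their exponential series. For small $\gamma$, the respective errors are at most
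$$(ednr/k)^k\le e^{-k\Gamma/(2d)}\qquad\text{and}\qquad(e/8)^J\le e^{-k\Gamma}.$$
The product of the two truncated series lies in $\mathcal V$. Therefore $|u|\le3e^{-k\Gamma/(2d)}$ on $S\times[0,T]$.

By Parseval's identity, $\|u(T)\|\ge c\,(2n+1)^{-d/2}e^{-k\Gamma/(4d)}$. Since $n\le4k\Gamma$, for small $\gamma$ we obtain
$$\sqrt T\,C_T\ge e^{k\Gamma/(8d)}\ge\exp\big(c\,\Gamma^{2-2/d}/T\big).\qquad∎$$
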